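\documentclass[10pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{exa}[thm]{Example}
\numberwithin{equation}{section}

\newcommand{\OO}{\mathcal{O}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\At}{\operatorname{At}}
\newcommand{\ch}{\operatorname{ch}}
\newcommand{\rk}{\operatorname{rk}}

\begin{document}

\title{Miyaoka's inequality for Fano manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the class $3c_2-c_1^2$ of a Fano manifold is non-negative on every product of nef divisors, with no assumption on the Picard number or on the stability of the tangent bundle. The same holds for $\QQ$-factorial Fano varieties with Gorenstein terminal singularities. The constant $3$ is sharp, and was conjectured by Iwai, Jiang and Liu.
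\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

This paper concerns the second Chern class of Fano manifolds. We begin by recalling what is known when the canonical class has the opposite sign.

If $X$ is a complex projective manifold of dimension $n$ with $K_X$ nef, then a theorem of Miyaoka \cite{Mi} says that
\begin{equation}\label{eq:Miyaoka}
\bigl(3c_2(X)-c_1(X)^2\bigr)\cdot H_1\cdots H_{n-2}\geq 0
\end{equation}
for all nef divisors $H_1,\dots,H_{n-2}$. If $X$ is Fano and carries a K\"ahler--Einstein metric, then \eqref{eq:Miyaoka} holds for $H_i=-K_X$ by Yau's Chern number inequality \cite{Ya}. Algebraically, this reflects the semistability of the canonical extension of $T_X$ by $\OO_X$, due to Tian \cite{Ti}; see \cite{HI} for a version with an error term that depends on the delta invariant. Many Fano manifolds have unstable tangent bundle, however, and one must then control the destabilizing subsheaves.

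Inequalities of the form
\begin{equation}\label{eq:KM}
c_1(X)^n\leq b\; c_2(X)\cdot c_1(X)^{n-2}
\end{equation}
go back to Kawamata's work on the boundedness of Fano threefolds \cite{Ka}. Through the Riemann--Roch formula, they are a basic tool in the classification of Fano varieties. Iwai--Jiang--Liu \cite{IJL} proved \eqref{eq:KM} for terminal weak Fano varieties with $b$ depending on $n$, and conjectured \cite[\S 1]{IJL} that $b$ should be Miyaoka's constant $3$.

The case of Picard number one is fairly well understood. J.~Liu \cite{JL} treated manifolds using minimal rational curves. H.~Liu and J.~Liu obtained $b=4$ for $\QQ$-factorial terminal Fano varieties \cite{LL}, and $b=3$ in dimension three \cite{LL2}. For arbitrary Picard number, the best constant to date is due to H.~Liu \cite{HL}, who proved \eqref{eq:Miyaoka} with $4$ in place of $3$ whenever $X$ is canonical and $-K_X$ is nef. This leaves the following question.

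\medskip
\noindent{\bf Question 1}: Does every Fano manifold satisfy \eqref{eq:Miyaoka}?
\medskip

We show that the answer is yes, and that mild singularities may be allowed.

\begin{thm}[Theorem \ref{thm:main}]\label{thm:intro}
Let $V$ be a Fano manifold of dimension $n\geq2$ or, more generally, a $\QQ$-factorial Fano variety with Gorenstein terminal singularities. Then
\[
\bigl(3c_2(V)-c_1(V)^2\bigr)\cdot H_1\cdots H_{n-2}\geq 0
\]
for all nef divisors $H_1,\dots,H_{n-2}$. If the $H_i$ are ample, equality holds only for $V=\PP^2$. In particular, \eqref{eq:KM} holds with $b=3$.
\end{thm}

The constant is optimal in every dimension, since equality holds for $V=\PP^2\times V'$ when the $H_i$ are pulled back from $V'$. Table \ref{tab:examples} shows that none of the hypotheses ``Gorenstein'', ``terminal'' and ``$-K_V$ ample'' can be dropped. In particular, the conjecture does not extend to all terminal weak Fano varieties.

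\begin{table}[htbp]
\small
\centering
\caption{Varieties on which \eqref{eq:KM} fails for $b=3$; see Example \ref{exa:sharp}.}
\label{tab:examples}
\begin{tabular}{lcl}
\hline
Variety & $c_1^n/c_2c_1^{n-2}$ & Remark\\
\hline
$\PP(1,1,6,14,21)$ & $1849/587$ & terminal Fano\\
$\PP(1,1,1,6,9)$ & $54/17$ & Gorenstein canonical Fano\\
crepant resolution of $\PP(1,1,1,6,9)$ & $54/17$ & smooth weak Fano\\
terminalization of $\PP(1,2,5,7)$ & $225/73$ & terminal weak Fano threefold\\
\hline
\end{tabular}
\end{table}

As in the papers above, we apply the Bogomolov--Gieseker inequality and the Hodge index theorem to a Harder--Narasimhan filtration. H.~Liu \cite{HL} does this for the canonical extension, and shows that its maximal slope is at most half of its degree. The constant $3$ would follow if ``half'' could be replaced by ``a third'', but that is already false for $\PP(\OO_{\PP^2}\oplus\OO_{\PP^2}(2))$. We work instead with the extension of the tangent bundle defined by all line bundles at once, and we analyze the subsheaves whose slope exceeds a third of the degree. These have rank one or two. Those which define a foliation by surfaces are excluded by differentiating adjoint sections along the leaves. Those of rank one do occur, and we show that they force the slopes transverse to the leaves to be small.

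The last step uses a result that holds on any projective manifold: the first jet bundle of a big and semiample line bundle has non-negative slopes with respect to every movable class (Theorem \ref{thm:jets}). This also gives a stronger inequality for Fano varieties of large index (Corollary \ref{cor:index}).

\subsection*{Organization of this paper}
Section 2 collects background on slopes, Atiyah algebras and foliations. In Section 3, we bound the degree of a subsheaf of an Atiyah algebra by means of adjoint linear systems on its leaves, and deduce Theorem \ref{thm:jets}. In Section 4, we examine the destabilizing subsheaves on a Fano variety case by case, prove Theorem \ref{thm:main}, and verify Table \ref{tab:examples}.

\section{Preliminaries}

We work over $\mathbb{C}$. Throughout, $X$ is a smooth projective variety of dimension $n$. An open set is \emph{big} if its complement has codimension at least two. We often write line bundles additively, and we omit pullbacks of line bundles from the notation when the map is clear.

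\subsection{Slopes}\label{ss:slopes}
A curve class $\gamma$ is \emph{movable} if it is non-negative on all effective divisors. This property is preserved by birational pullback and by surjective pushforward. For a torsion-free sheaf $G$, we put $\deg G=c_1(G)\cdot\gamma$ and $\mu(G)=\deg G/\rk G$.

We use the following facts from \cite{GKP}. Harder--Narasimhan (HN) filtrations exist; we write $\mu_{\max}$ and $\mu_{\min}$ for their extreme slopes. There is no nonzero map $G\to G'$ if $\mu_{\min}(G)>\mu_{\max}(G')$. Finally, $\mu_{\min}$ is additive under tensor products taken modulo torsion.

\begin{lem}\label{lem:BG}
Let $A,H_1,\dots,H_{n-2}$ be nef divisors with $A^2H_1\cdots H_{n-2}>0$, and set
\begin{equation}\label{eq:omega}
\omega=\frac{H_1\cdots H_{n-2}}{A^2H_1\cdots H_{n-2}},\qquad \gamma=A\cdot\omega.
\end{equation}
If the HN factors of a torsion-free sheaf $G$ have ranks $r_i$ and slopes $\mu_i$, then
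\[
2\ch_2(G)\cdot\omega\leq\sum r_i\mu_i^2.
\]
In particular, $2\ch_2(G)\cdot\omega\leq\mu_{\max}(G)\deg G\leq(\deg G)^2$ whenever $\mu_{\min}(G)\geq0$.
\end{lem}

\begin{proof}
For an HN factor $G_i$, the Bogomolov--Gieseker inequality \cite[Theorem 3.2]{La} reads $2r_i\ch_2(G_i)\cdot\omega\leq c_1(G_i)^2\cdot\omega$. Since $A^2\omega=1$, the Hodge index theorem bounds the right-hand side by $(r_i\mu_i)^2$. Now sum over $i$.
\end{proof}

\subsection{Foliations and direct images}
A \emph{foliation} is a nonzero saturated subsheaf $F\subseteq T_X$ that is closed under the Lie bracket. We need the following two theorems.

\begin{thm}[{Campana--P\u{a}un \cite[Theorem 1.1]{CP}}]\label{thm:CP}
If $F$ is a foliation with $\mu_{\min}(F)>0$ for some movable class, then $F$ is algebraically integrable and the closure of its general leaf is rationally connected.
\end{thm}

\begin{thm}[{\cite[Theorem D]{DM}, after Viehweg, Campana and Fujino}]\label{thm:wp}
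Let $g\colon Z\to X$ be a surjective morphism of smooth projective varieties with connected fibres. Let $(Z,\Theta)$ be log canonical, and let $J$ be a Cartier divisor with $J\sim_\QQ m(K_{Z/X}+\Theta)$ for some integer $m\geq1$. Then $g_*\OO_Z(J)$ is weakly positive.
\end{thm}

Torsion-free quotients of a weakly positive sheaf have pseudoeffective determinant. A nonzero weakly positive sheaf therefore has $\mu_{\min}\geq0$ for every movable class.

\subsection{Atiyah algebras}\label{ss:Atiyah}
For a line bundle $L$, let $\At(L)$ be the sheaf of differential operators $L\to L$ of order at most one \cite{At}. It is closed under commutators, and the symbol map gives an exact sequence
\[
0\to\OO_X\to\At(L)\to T_X\to0.
\]
If $f\colon Y\to B$ is a morphism of smooth varieties and $L$ is a line bundle on $B$, then
\begin{equation}\label{eq:pullback}
\At(f^*L)=T_Y\times_{f^*T_B}f^*\At(L).
\end{equation}

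Given line bundles $L_1,\dots,L_r$ on $X$, let $R$ be the fibre product of the $\At(L_j)$ over $T_X$, so that
\begin{equation}\label{eq:Euler}
0\to\OO_X^{\oplus r}\to R\xrightarrow{\ a\ }T_X\to0.
\end{equation}
This is a generalized Euler sequence in the sense of Jaczewski \cite{Ja}. If $L$ is an integral combination of the $L_j$, the Leibniz rule gives a map $R\to\At(L)$. It respects symbols and brackets, and its kernel is a trivial bundle.

\begin{lem}\label{lem:fol}
Let $W$ be the maximal destabilizing subsheaf of $R$ for a movable class, and suppose $\mu(W)>0$. Then $W$ is closed under the bracket, and the saturation $F$ of $a(W)$ in $T_X$ is an algebraically integrable foliation with rationally connected general leaf. Moreover, $\deg W\leq\deg a(W)\leq\deg F$.
\end{lem}

\begin{proof}
The bracket induces an $\OO_X$-linear map $W\otimes W\to R/W$, which vanishes because $2\mu(W)>\mu_{\max}(R/W)$. Subsheaves of $\OO_X^{\oplus r}$ have degree at most zero. This gives the inequalities, and shows that $a(W)\neq0$. Thus $F$ is a foliation. Since $W\to F$ is generically surjective, we have $\mu_{\min}(F)\geq\mu(W)$, and Theorem \ref{thm:CP} applies.
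\end{proof}

\subsection{Log leaves}\label{ss:logleaf}
Let $F$ be an algebraically integrable foliation of rank $p$, and let $W\subseteq F$ be a subsheaf of rank $p$. Write
\[
\det F=\det W+E,
\]
where $E$ is the effective divisor defined by the inclusion. By resolution of singularities, we can choose a closed subset $\Sigma\subsetneq X$ and morphisms of smooth projective varieties
\[
X\xleftarrow{\ \pi\ }Y\xrightarrow{\ f\ }B
\]
with the following properties:
\begin{itemize}
\item[(a)] $\pi$ is birational, and $f$ is a surjection with connected fibres which induces $F$;
\item[(b)] over $X\setminus\Sigma$, the map $\pi$ is an isomorphism and $W$ is a subbundle of $T_X$;
\item[(c)] every divisorial component of $\Sigma$ is a component of $E$;
\item[(d)] $\Delta=\pi^{-1}(\Sigma)_{\mathrm{red}}$ is a simple normal crossing divisor.
\end{itemize}
Let $S$ be a general fibre of $f$, and put $D=\Delta|_S$. We call $(S,D)$ a \emph{log leaf} of $W$. This is a variant of a notion of Araujo--Druel \cite{AD}. Note that $S\setminus D$ is a submanifold of $X$ whose tangent bundle is the restriction of $W$.

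\section{General bound for the maximal slope}

In this section, $\gamma$ is an arbitrary movable class. We keep the notation of \S\ref{ss:logleaf}.

\subsection{The graph of the foliation}
Following Bogomolov--McQuillan \cite{BM}, we regard the leaves as a family over $X$ itself.

\begin{lem}\label{lem:graph}
There exist a smooth projective variety $Z$ with a reduced simple normal crossing divisor $\Delta_Z$, morphisms $g,q\colon Z\to X$, a big open set $X^\circ\subseteq X$, and a morphism $\sigma\colon X^\circ\to Z$ with $g\sigma=q\sigma=\mathrm{id}$, such that:
\begin{itemize}
\item[(i)] over a dense open set $X_0\subseteq X\setminus\Sigma$, the family $g\colon(Z,\Delta_Z)\to X$ is $X_0\times_B(Y,\Delta)$, the map $q$ is induced by $\pi$, and $\sigma$ is the diagonal;
\item[(ii)] near $\sigma(X^\circ)$, the maps $g$ and $q$ are smooth, $dq$ identifies $T_{Z/X}$ with $q^*F$, and $\Delta_Z\leq q^*E$.
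\end{itemize}
\end{lem}

\begin{proof}
Choose a big open set $X^\circ$ over which $\pi$ is an isomorphism, $F$ is a subbundle, $W$ is locally free, and $\Sigma$ is a smooth divisor or empty. Choose $X_0\subseteq X^\circ\setminus\Sigma$ lying over the locus in $B$ where $(Y,\Delta)$ is relatively simple normal crossing. Then $Z_0=X_0\times_BY$ is smooth and irreducible of dimension $n+p$. Let $Z'$ be its closure in $X\times Y$, and let $Z''$ be the normalization of $Z'$.

Around a point of $X^\circ$, choose an analytic chart $U=U'\times U''$ in which $F$ is tangent to the first factor. The manifold $\Lambda=U\times_{U''}U$ has dimension $n+p$. It lies in $Z'$, because $f$ is constant on the slices $U'\times\{t\}$. Hence $\Lambda$ is a smooth analytic branch of $Z'$, and is identified with an open subset of $Z''$. The diagonals of these branches agree over $X_0$, so they glue to a section $\sigma\colon X^\circ\to Z''$.

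Both projections $\Lambda\to U$ are submersions, and the relative tangent bundle of the first is $q^*F$. Let $\Delta''\subset Z''$ be the closure of $X_0\times_B\Delta$. On $\Lambda$, it is contained in the smooth divisor $q^{-1}(\Sigma)$. It is therefore smooth there, and at most $q^*E$ by (c). Finally, take a log resolution $Z$ of $(Z'',\Delta'')$ which is an isomorphism over the simple normal crossing locus, and let $\Delta_Z$ be the strict transform of $\Delta''$.
\end{proof}

\subsection{Adjoint sections on the leaves}
Part (i) of the next proposition is a form of the pseudoeffectivity theorems of \cite{CP} and \cite[Proposition 4.1]{Dr}. Part (ii) says that the bound improves when $W$ acts on the adjoint bundle and there is a second section.

\begin{prop}\label{prop:adjoint}
Let $(S,D)$ be a log leaf of $W$, and let $L$ be a semiample line bundle on $X$.
\begin{itemize}
\item[(i)] If $h^0(S,m(K_S+D)+L)\geq1$ for some $m\geq1$, then $m\deg W\leq\deg L$.
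\item[(ii)] Suppose that the inclusion $W\to T_X$ lifts to an $\OO_X$-linear map $W\to\At(L-\det W)$. If $h^0(S,K_S+D+L)\geq2$, then
\[
\deg W+\mu_{\min}(W)\leq\deg L.
\]
\end{itemize}
\end{prop}

\begin{proof}
Put $M=L-m\det W$ and $J=m(K_{Z/X}+\Delta_Z)+q^*L$, where $m=1$ in case (ii). Since $q^*L$ is semiample, Bertini's theorem gives $J\sim_\QQ m(K_{Z/X}+\Theta)$ with $(Z,\Theta)$ log canonical. The fibre of $\mathcal{E}=g_*\OO_Z(J)$ at a general point $x$ is $H^0(S,m(K_S+D)+L)$, where $S$ is the fibre of $f$ through $x$. So $\mathcal{E}\neq0$, and $\mu_{\min}(\mathcal{E})\geq0$ by Theorem \ref{thm:wp}. By Lemma \ref{lem:graph}(ii), near $\sigma(X^\circ)$ we have an inclusion
\begin{equation}\label{eq:incl}
\OO_Z(J)\subseteq q^*\bigl(L-m\det F+mE\bigr)=q^*M.
\end{equation}

(i) Restricting to $\sigma$ gives a map $\mathcal{E}\to M$ over $X^\circ$, which extends to $X$ because $M$ is a line bundle. At a general point $x$, this map evaluates a section on $S$ at the point $x\in S$. It is therefore nonzero, and $\deg M\geq0$.

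(ii) Write $\nabla_w$ for the operator on $M$ defined by a local section $w$ of $W$. By \eqref{eq:incl}, a local section of $\mathcal{E}$ over $X^\circ$ gives a section $s(x,y)$ of $q^*M$ near $\sigma$. Here $x$ and $y$ denote the images of a point under $g$ and $q$. For fixed $x$, the point $y$ moves in the local leaf through $x$, and $w$ is tangent to this leaf. We can thus define
\[
\theta(s\otimes w)(x)=\bigl(\nabla_w\,s(x,\cdot)\bigr)(x).
\]
This is $\OO_X$-linear in $w$. It is also $\OO_X$-linear in $s$, because functions of $x$ are not differentiated. We obtain a map $\theta\colon\mathcal{E}\otimes W\to M$ over $X^\circ$, and hence over $X$.

The operators $\nabla_w$ define a connection on $M|_{S\setminus D}$, and $H^0(S,K_S+D+L)$ embeds in $H^0(S\setminus D,M)$. If $\theta=0$, then every section in this subspace has zero covariant derivative at a general point of $S$, and so is horizontal. This is impossible, since the horizontal sections of a line bundle on a connected manifold span at most a line. Hence $\theta\neq0$, and
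\[
\deg M\geq\mu_{\min}(\mathcal{E})+\mu_{\min}(W)\geq\mu_{\min}(W).\qedhere
\]
\end{proof}

When $W$ comes from an Atiyah algebra, the boundary $D$ cannot be too small.

\begin{lem}\label{lem:boundary}
Let $L$ be nef and big. Suppose that $W$ is closed under the bracket and that $W\to T_X$ has a bracket-preserving $\OO_X$-linear lift to $\At(L)$. Then $c_1(L|_S)$ is a rational linear combination of the classes of the components of $D$. In particular, some component $D_0$ of $D$ satisfies $L^{p-1}\cdot D_0>0$.
\end{lem}

\begin{proof}
The lift defines a flat connection on $L|_{S\setminus D}$. Hence $c_1(L|_S)$ lies in the kernel of $H^2(S,\QQ)\to H^2(S\setminus D,\QQ)$, which is spanned by the components of $D$. For the last assertion, intersect with $L^{p-1}$ and use $L^p\cdot S>0$.
\end{proof}

\subsection{The maximal slope of an Atiyah algebra}
The next theorem should be compared with Wahl's characterization of projective space \cite{Wa}, and with H\"oring's theorem \cite{Ho} that $\Omega_X\otimes L$ is generically nef unless $(X,L)$ is birationally a scroll. For jets there are no exceptions. Slopes of sheaves of differential operators were used earlier in Fano geometry by Ran--Clemens \cite{RC}.

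\begin{thm}\label{thm:jets}
Let $L$ be a big and semiample line bundle on a smooth projective variety $X$. Then, for every movable class,
\[
\mu_{\max}(\At(L))\leq\deg L.
\]
Equivalently, the jet bundle $J^1(L)=\At(L)^*\otimes L$ has $\mu_{\min}\geq0$.
\end{thm}

\begin{proof}
We first recall a standard fact. If $L$ is nef and big on a smooth projective variety $T$ of dimension $k$, then $h^0(K_T+jL)\neq0$ for some $1\leq j\leq k+1$. Indeed, by Kawamata--Viehweg vanishing, this number is given for $j\geq1$ by a nonzero polynomial of degree $k$.

Let $W\subseteq\At(L)$ be the maximal destabilizing subsheaf, and let $\nu$ be its slope. We may assume $\nu>0$. Let $p$ be the rank of $a(W)$, and let $(S,D)$ be a log leaf of $a(W)$, which exists by Lemma \ref{lem:fol}.

\noindent
\textbf{Case 1: $\rk W=p+1$.} Choose $1\leq j\leq p+1$ with $h^0(K_S+jL)\neq0$. By Lemma \ref{lem:fol} and Proposition \ref{prop:adjoint}(i),
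\[
(p+1)\nu\leq\deg a(W)\leq j\deg L\leq(p+1)\deg L.
\]

\noindent
\textbf{Case 2: $\rk W=p$.} Now $W\cong a(W)$, and Lemma \ref{lem:boundary} gives a component $D_0$ of $D$ on which $L$ is nef and big. Choose $1\leq j\leq p$ with $h^0(K_{D_0}+jL)\neq0$. Since $H^1(S,K_S+jL)=0$, such a section lifts to $K_S+D_0+jL$. Proposition \ref{prop:adjoint}(i) then gives $p\nu\leq j\deg L\leq p\deg L$.
\end{proof}

\section{Precise bound for the second Chern class}

We now turn to Fano varieties. Terminal varieties are smooth in codimension two, so their second Chern class can be intersected with $n-2$ Cartier divisors.

\begin{thm}\label{thm:main}
Let $V$ be a $\QQ$-factorial Fano variety of dimension $n\geq2$ with Gorenstein terminal singularities. Then
\[
\bigl(3c_2(V)-c_1(V)^2\bigr)\cdot H_1\cdots H_{n-2}\geq 0
\]
for all nef divisors $H_1,\dots,H_{n-2}$. If the $H_i$ are ample, equality holds if and only if $V=\PP^2$.
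\end{thm}

The proof is completed in \S\ref{ss:proof}, after we have treated the two main cases.

\subsection{Setting}\label{ss:setting}
By continuity, we may assume that the $H_i$ are ample and Cartier. Let $X\to V$ be a resolution which is an isomorphism over $V_{\mathrm{reg}}$; thus $X=V$ when $V$ is smooth. Let $A$ be the pullback of $-K_V$, a big and semiample line bundle. Define $\omega$ and $\gamma$ on $X$ by \eqref{eq:omega}. These classes are positive multiples of general complete intersections, which lie in $V_{\mathrm{reg}}$. Hence
\[
\deg T_X=\deg A=c_1(X)^2\cdot\omega=1,
\]
and the inequality to be proved is
\begin{equation}\label{eq:goal}
2\ch_2(T_X)\cdot\omega\leq\tfrac13.
\end{equation}
The tangent sheaf of a $\QQ$-factorial klt Fano variety is ample on general complete intersection curves of large degree \cite[Proposition 3.6]{LL}. Therefore
\begin{equation}\label{eq:genample}
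\mu_{\min}(T_X)>0.
\end{equation}

Since $H^1(X,\OO_X)=H^1(V,\OO_V)=0$, the group $\operatorname{Pic}(X)$ is finitely generated. We let $R$ be the extension \eqref{eq:Euler} associated to a set of generators. It maps to $\At(L)$ for every line bundle $L$, and it satisfies $\ch_2(R)=\ch_2(T_X)$, $\deg R=1$ and $\mu_{\min}(R)\geq0$.

For $\pi\colon Y\to X$ as in \S\ref{ss:logleaf}, we write
\[
K_Y+A\sim\Gamma,
\]
where $\Gamma$ is exceptional over $V$. As $V$ is terminal, $\Gamma$ is effective and contains every prime divisor of $Y$ that is exceptional over $V$.

\subsection{Destabilizers of rank one}

\begin{prop}\label{prop:rank1}
If $\At(A)$ has a subsheaf $W$ of rank one with $\deg W>\tfrac13$, then $2\ch_2(T_X)\cdot\omega<\tfrac13$.
\end{prop}

\begin{proof}
We may assume that $W$ is saturated, hence a line bundle. Put $\nu=\deg W$. The symbol map is injective on $W$, and the saturation of its image is a line bundle $F=W+E$. By Theorem \ref{thm:CP}, $W$ has a log leaf $(S,D)$ with $S\cong\PP^1$. We estimate $\ch_2(T_X/F)$ and $\ch_2(F)$ separately.

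\smallskip\noindent
\textbf{Step 1: the log leaf.} The bound $\nu\leq\frac12$ in this step is due to H.~Liu \cite{HL}. Put $d=A\cdot S=2+\Gamma\cdot S\geq2$. By Lemma \ref{lem:boundary} we have $\deg D\geq1$, so $d(K_S+D)+A$ has a nonzero section. Proposition \ref{prop:adjoint}(i) gives $d\nu\leq1$. It follows that
\[
d=2,\qquad \Gamma\cdot S=0,\qquad \tfrac13<\nu\leq\tfrac12.
\]
If $\deg D\geq2$, the same proposition with $L=\OO_X$ would give $\nu\leq0$. So $D$ is a single point.

Thus $\Delta$ has a unique component dominating $B$, and this component is birational to $B$. It is not exceptional over $V$, because $\Gamma\cdot S=0$. Let $E_0$ be its image in $X$, and let $\iota\colon B\dashrightarrow E_0$ be the resulting birational map.

By resolving $\iota$ and then flattening $f$, we find smooth birational models $\pi'\colon Y'\to X$ and $f'\colon Y'\to B'$ with two properties. First, $\iota$ is a morphism on $B'$. Second, every prime divisor of $Y'$ whose image in $B'$ has codimension at least two is $\pi'$-exceptional. The line bundle $N=\iota^*A$ on $B'$ is semiample. It is also big, since $-K_V$ is ample and $E_0$ is not contracted in $V$. On $Y'$ and $B'$ we use the movable classes $\pi'^*\gamma$ and $f'_*\pi'^*\gamma$, and we set $\varepsilon=\deg N$.

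\smallskip\noindent
\textbf{Step 2: $\varepsilon\leq1-2\nu$.} We use the notation of Lemma \ref{lem:graph}. Let $C\subset X^\circ$ be a general complete intersection curve whose class is a multiple of $\gamma$. Then $Z_C=g^{-1}(C)$ is a smooth surface, fibred over $C$ with general fibre $\Phi\cong\PP^1$. It has two distinct sections, namely $\sigma$ and the horizontal part $\tau$ of $\Delta_Z|_{Z_C}$. The map $q$ restricts to the inclusion of $C$ on $\sigma$, and to $\iota\circ f$ on $\tau$. Let $\tilde A$ be the restriction of $q^*A$ to $Z_C$. It is nef, and Lemma \ref{lem:graph} gives
\begin{gather*}
\tilde A\cdot\Phi=2,\qquad \tilde A\cdot\sigma=A\cdot C,\qquad \tilde A\cdot\tau=N\cdot f'_*C,\\
\sigma^2=F\cdot C,\qquad \sigma\cdot\tau\leq E\cdot C.
\end{gather*}

Since $\tilde A-2\sigma$ has degree zero on $\Phi$, we can write
\[
\tilde A-2\sigma\equiv c\,\Phi+\Xi,
\]
where $\Xi$ is a rational combination of the fibre components disjoint from $\sigma$. These components have negative definite intersection matrix. On each of them, $\Xi$ has the same degree as $\tilde A$, which is non-negative. Hence $-\Xi$ is effective, and
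\[
(\tilde A-2\sigma)\cdot\tau\leq c=(\tilde A-2\sigma)\cdot\sigma.
\]
It follows that $N\cdot f'_*C\leq(A-2F+2E)\cdot C=(A-2W)\cdot C$, as claimed.

\smallskip\noindent
\textbf{Step 3: $\mu_{\max}(f'^*\At(N))\leq\varepsilon$.} Let $G$ be the maximal destabilizing subsheaf of $f'^*\At(N)$. The line bundle $F'=\ker df'$ has degree $\deg F>0$. Differentiation along the fibres of $f'$ induces an $\OO_{Y'}$-linear map
\[
F'\otimes G\to f'^*\At(N)/G,
\]
which vanishes for slope reasons. So $G$ is constant along the general fibre. It therefore agrees generically with $f'^*G_B$ for a saturated subsheaf $G_B\subseteq\At(N)$.

As $G$ is saturated, it agrees with $f'^*G_B$ over the whole of the big open subset of $B'$ on which $G_B$ is a subbundle. The divisors of $Y'$ lying over the complement are $\pi'$-exceptional, and so have degree zero. Hence $\mu(G)=\mu(G_B)$. This is at most $\varepsilon$ by Theorem \ref{thm:jets}, applied to $(B',N)$.

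\smallskip\noindent
\textbf{Step 4: the quotient $T_X/F$.} Let $X'\subseteq X$ be a big open set over which $\pi'$ is an isomorphism, and let $N_X$ be the line bundle on $X$ extending $f'^*N|_{X'}$. By \eqref{eq:pullback}, there is a map $\At(N_X)\to f'^*\At(N)$ over $X'$ whose kernel is mapped isomorphically onto $F$ by the symbol. The resulting lift $F\to\At(N_X)$ extends to $X$, since both sheaves are locally free. Its cokernel $Q$ fits into an exact sequence
\[
0\to\OO_X\to Q\to T_X/F\to0
\]
on all of $X$. In particular, $Q$ is torsion-free, $\deg Q\leq1-\nu$, and $\mu_{\min}(Q)\geq0$ by \eqref{eq:genample}.

Over $X'$, the sheaf $Q$ embeds in $f'^*\At(N)$. Steps 2 and 3 thus give $\mu_{\max}(Q)\leq1-2\nu$. By Lemma \ref{lem:BG},
\begin{equation}\label{eq:quotient}
2\ch_2(T_X/F)\cdot\omega=2\ch_2(Q)\cdot\omega\leq(1-2\nu)(1-\nu).
\end{equation}

\smallskip\noindent
\textbf{Step 5: the line bundle $F$.} Let $E_i$ be a component of $E$. The map $W\to\At(A)$ does not vanish along $E_i$, because $W$ is saturated, but its symbol does. We thus get a nonzero map $W|_{E_i}\to\OO_{E_i}$. Hence $W\cdot E_i\cdot\omega\leq0$ for every $i$, and so $W\cdot E\cdot\omega\leq0$.

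Put $\eta=E\cdot\gamma$. By \eqref{eq:genample}, we have $0\leq\eta\leq1-\nu<2\nu$. The Hodge index theorem now gives
\[
2\ch_2(F)\cdot\omega=(W+E)^2\cdot\omega\leq(W-E)^2\cdot\omega\leq(\nu-\eta)^2\leq\nu^2.
\]
Adding \eqref{eq:quotient} and using $\frac13<\nu\leq\frac12$, we conclude that
\[
2\ch_2(T_X)\cdot\omega\leq\nu^2+(1-2\nu)(1-\nu)=\tfrac13+3\left(\nu-\tfrac13\right)\left(\nu-\tfrac23\right)<\tfrac13.\qedhere
\]
\end{proof}

\subsection{Destabilizers of rank two}
The next proposition is the reason for working with $R$ rather than $\At(A)$: its proof requires $W$ to act on the line bundle $\det W$.

\begin{prop}\label{prop:rank2}
Suppose that the maximal destabilizing subsheaf $W$ of $R$ has rank two and injects into $T_X$. Then $\mu(W)\leq\frac13$.
\end{prop}

\begin{proof}
Suppose that $\nu=\mu(W)>\frac13$. By Lemma \ref{lem:fol}, $W$ has a log leaf $(S,D)$ where $S$ is a rational surface.

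\smallskip\noindent
\textbf{Step 1: numerical constraints.} Since $W\subseteq R$ maps to $\At(A-\det W)$, Proposition \ref{prop:adjoint}(ii) applies with $L=A$. As $\deg W+\mu_{\min}(W)=3\nu>1$, it shows that
\[
h^0(S,K_S+D+A)\leq1.
\]
On the other hand, $K_S+A\sim\Gamma|_S$ is effective, and it has no higher cohomology by Kawamata--Viehweg vanishing. The restriction sequence for $D$ therefore gives
\[
h^0(S,K_S+A)=1,\qquad h^0(D,K_D+A)=0.
\]
By Riemann--Roch, $h^0(S,K_S+A)=1+\frac12A\cdot(K_S+A)$. The first equality thus says that
\begin{equation}\label{eq:AGamma}
A\cdot\Gamma|_S=0.
\end{equation}
For a connected component $D'$ of $D$, the second equality gives $0\geq\chi(K_{D'}+A)=A\cdot D'-\chi(\OO_{D'})$. Since $D'$ is reduced and connected, we obtain
\begin{equation}\label{eq:AD}
A\cdot D'\leq1.
\end{equation}

\smallskip\noindent
\textbf{Step 2: the image of $S$ in $V$ is a smooth del Pezzo surface.} Let $U$ be the normalization of the image of $Y$ in $V\times B$. The morphism $u\colon U\to V$ is birational, and it is finite on the fibres of $U\to B$. Its exceptional locus has pure codimension one, because $V$ is $\QQ$-factorial \cite[Corollary 2.63]{KM}.

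Suppose that a $u$-exceptional prime divisor dominates $B$. Its strict transform in $Y$ is a component of $\Gamma$, and it meets $S$ in a curve which is not contracted in $U$, hence not contracted in $V$. This curve has positive $A$-degree, contradicting \eqref{eq:AGamma}.

So $u$ is an isomorphism near the general fibre $\bar S$ of $U\to B$. The singular locus of $V$ has dimension at most $n-3$, while $\dim B=n-2$. Hence $\bar S$ lies in $V_{\mathrm{reg}}\subseteq X$, and it is smooth with trivial normal bundle. Thus $-K_{\bar S}=A|_{\bar S}$ is ample, and $\pi$ restricts to a birational morphism $\beta\colon S\to\bar S$.

\smallskip\noindent
\textbf{Step 3: the boundary.} We have $D=\beta^{-1}(\Sigma\cap\bar S)$, and $\beta$ has connected fibres. By \eqref{eq:AD}, the irreducible curves in $\Sigma\cap\bar S$ are therefore pairwise disjoint, and each has anticanonical degree one. By Lemma \ref{lem:boundary}, $-K_{\bar S}$ is numerically a rational combination of these curves. Since $K_{\bar S}^2>0$, one of them, say $C$, satisfies $C^2>0$.

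The Hodge index theorem gives $K_{\bar S}^2\,C^2\leq(K_{\bar S}\cdot C)^2=1$. Equality must hold, and so $C\sim-K_{\bar S}$. Thus $C$ is an integral curve of arithmetic genus one, and all of its points have multiplicity at most two. It follows that $(\bar S,\frac12C)$ is log canonical. As $D$ contains $\beta^{-1}(C)$, we get
\[
2(K_S+D)+A\ \geq\ \beta^*(2K_{\bar S}+C)+A\ \sim\ 0.
\]
Proposition \ref{prop:adjoint}(i) with $m=2$ now gives $4\nu\leq1$, a contradiction.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}\label{ss:proof}
Let $W$ be the maximal destabilizing subsheaf of $R$, and let $\nu>0$ be its slope. Let $F$ be the foliation of Lemma \ref{lem:fol}. Since $\mu_{\min}(R)\geq0$, we have $\deg W\leq1$, so $\rk W\leq2$ if $\nu>\frac13$. By Proposition \ref{prop:rank2}, there are three cases to consider.

\smallskip\noindent
\textbf{Case 1: $\nu>\frac13$ and $\rk W=1$.} The symbol of $W$ is nonzero, so $W$ injects into $\At(A)$. By Proposition \ref{prop:rank1}, \eqref{eq:goal} holds strictly.

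\smallskip\noindent
\textbf{Case 2: $\nu>\frac13$, $\rk W=2$ and $\rk F=1$.} Here $F$ is a line bundle with $\deg F\geq2\nu>\frac23$. Its preimage $P$ in $\At(A)$ is an extension of $F$ by $\OO_X$, so $c_1(P)=F$ and $c_2(P)=0$. If $P$ is not semistable, it has a subsheaf of rank one and degree greater than $\frac13$, and Proposition \ref{prop:rank1} applies again. If $P$ is semistable, the Bogomolov--Gieseker inequality gives $F^2\cdot\omega\leq0$. Then Lemma \ref{lem:BG} and \eqref{eq:genample} give
\[
2\ch_2(T_X)\cdot\omega\leq2\ch_2(T_X/F)\cdot\omega\leq(1-\deg F)^2<\tfrac19.
\]
Either way, \eqref{eq:goal} holds strictly.

\smallskip\noindent
\textbf{Case 3: $\nu\leq\frac13$.} Lemma \ref{lem:BG}, applied to $R$, gives \eqref{eq:goal}.

\smallskip
It remains to discuss equality, which can only occur in Case 3. By Lemma \ref{lem:BG}, it forces every HN slope of $R$ to be $0$ or $\frac13$. Then $W$ has rank three and degree one. So $\deg F\geq1$, and $F=T_X$ by \eqref{eq:genample}. In particular, $n\leq3$.

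If $n=3$, then $W\to T_X$ is an injection of sheaves of the same rank and degree. It is therefore an isomorphism along a general complete intersection curve $C$ of class proportional to $\gamma$. This gives a holomorphic connection on $A|_C$, which is impossible because $A\cdot C>0$. Hence $n=2$, and $V$ is a smooth del Pezzo surface. By Noether's formula $c_1^2+c_2=12$, equality holds exactly when $c_1^2=9$, that is, when $V=\PP^2$. \qed

\subsection{Higher index and examples}
For manifolds of Picard number one, bounds of the following type were obtained in \cite{JL}.

\begin{cor}\label{cor:index}
Let $V$ be as in Theorem \ref{thm:main}, and suppose that $-K_V\sim iL$ for a Cartier divisor $L$ and a positive integer $i$. Then, for all nef divisors $H_1,\dots,H_{n-2}$,
\[
\bigl(2i\,c_2(V)-(i-1)\,c_1(V)^2\bigr)\cdot H_1\cdots H_{n-2}\geq0.
\]
\end{cor}

\begin{proof}
We work in the setting of \S\ref{ss:setting}. The kernel of $R\to\At(L)$ is a trivial bundle, so Theorem \ref{thm:jets} gives $\mu_{\max}(R)\leq\deg L=1/i$. By Lemma \ref{lem:BG}, $2\ch_2(T_X)\cdot\omega\leq1/i$.
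\end{proof}

\begin{exa}\label{exa:sharp}
We verify Table \ref{tab:examples}. For a well-formed weighted projective space $\PP(a_0,\dots,a_n)$ that is smooth in codimension two, the Euler sequence gives
\[
\frac{c_1^n}{c_2\,c_1^{n-2}}=\frac{(\sum a_j)^2}{\sum_{j<k}a_ja_k}.
\]
Both Chern numbers are computed on a general complete intersection surface, which misses the singular locus. They are therefore unchanged by a crepant modification that is an isomorphism over the smooth locus.
\begin{itemize}
\item[(i)] The space $\PP(1,1,6,14,21)$ is terminal, by the Reid--Tai criterion (see also \cite{Kas}). The ratio is $1849/587>3$.
\item[(ii)] The space $\PP(1,1,1,6,9)$ is Gorenstein and canonical, and it is singular only along a curve. The ratio is $324/102=54/17>3$. Subdividing its fan at the average of the three generators of weight one is crepant, and gives a toric $\PP(1,2,3)$-bundle over $\PP^2$. Resolving the $A_1$ and $A_2$ points fibrewise gives a smooth weak Fano fourfold with the same ratio.
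\item[(iii)] The singularities of $\PP(1,2,5,7)$ are the isolated canonical points $\frac12(1,1,1)$, $\frac15(1,2,2)$ and $\frac17(1,2,5)$. A $\QQ$-factorial terminalization is a terminal weak Fano threefold with ratio $225/73>3$.
\end{itemize}
\end{exa}

\end{document}
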